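\documentclass[reqno, oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{qst}{Question}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
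\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Lat}{\mathrm{Lat}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Disk}{\mathrm{Disk}(\mathbb{C})}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Reductive Groups over the Sphere Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometric Satake equivalence recovers the representations of a split reductive group $H$ from the fusion product on an affine Grassmannian. We prove that the derived category of these representations, with its Koszul sign rule, lifts to an $\mathbb{E}_2$-monoidal category over the sphere spectrum. We deduce that the coordinate ring of $H$ lifts to a bialgebra whose underlying spectrum is a wedge of $0$-spheres. The degree of commutativity of the category is optimal: unless $H$ is a torus, there is no $\mathbb{E}_3$-monoidal lift, even over complex cobordism. The lift is made of Whittaker sheaves of spectra on Beilinson--Drinfeld Grassmannians, and the obstruction comes from a power operation.
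\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We study how much of a split connected reductive group $H$ over $\Z$ survives when the integers are replaced by the sphere spectrum $\bS$. There is a good reason to expect that something does. Let $G$ be the complex Langlands dual group of $H$, and let $\Gr\simeq\Omega G$ be its affine Grassmannian. The geometric Satake equivalence \cite{MV} constructs the representations of $H$ from sheaves on $\Gr$, and their tensor product from the $\E_2$, or fusion, product of $\Gr$. The space $\Gr$ and its product make no reference to a coefficient ring.

Consider for instance $G=GL_n(\bC)$. Here $\Gr$ contains Schubert varieties $F_{n,k}$, with $F_{n,1}=\mathbb{CP}^{n-1}$, and the homology of $F_{n,k}$ is the $k$th symmetric power of the standard representation $\HH_*(\mathbb{CP}^{n-1};\Z)$. Hahn and Yuan \cite{HY} used the Beilinson--Drinfeld Grassmannian to make $\Sigma^\infty_+\coprod_k F_{n,k}$ into a graded $\E_2$-ring. Thus one algebra of representations of $GL_n$, regarded as a ring, has an $\E_2$ counterpart over $\bS$. Our aim is to lift the whole category of representations, and with it the group.

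Write $\Rep(H)$ for the bounded derived category of algebraic representations of $H$ on finitely generated abelian groups. The sum of the positive coroots of $H$, evaluated at $-1$, is a central element $\epsilon$ which splits each representation into an even and an odd part. Let $\Rep^\epsilon(H)$ be the monoidal category $\Rep(H)$, with its symmetry multiplied by $-1$ on pairs of odd representations. This is the symmetry that fusion produces. Our first main theorem is:

\begin{thm}\label{thm:main}
There is an $\E_2$-monoidal stable category $\Rep_\bS(H)$, together with an equivalence
$$\Rep_\bS(H)\otimes\Z\simeq\Rep^\epsilon(H)$$
of $\Z$-linear $\E_2$-monoidal categories. All mapping spectra in $\Rep_\bS(H)$ are finite, and all objects are dualizable.
\end{thm}

\begin{rmk}
Suppose that $\epsilon=c(-1)$ for a central cocharacter $c$, as happens for $GL_n$ and whenever the center of $H$ is a torus. Shifting each representation by its $c$-weight is then a symmetric monoidal equivalence $\Rep^\epsilon(H)\simeq\Rep(H)$. For such groups, Theorem \ref{thm:main} also lifts the usual symmetry.
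\end{rmk}

The braiding allows us to lift the forgetful functor, and hence the coordinate ring $\cO(H)$. By a bialgebra in spectra we mean a coherently coassociative coalgebra in $\E_1$-rings.

\begin{thm}\label{thm:bialgebra}
The forgetful functor on $\Rep(H)$ lifts to a monoidal functor from $\Rep_\bS(H)$ to finite spectra. There is a bialgebra $\cO_\bS(H)$, whose underlying spectrum is a wedge of copies of $\bS$, and an equivalence of bialgebras
$$\cO_\bS(H)\otimes\Z\simeq\cO(H).$$
\end{thm}

For a torus, spectra graded by the character lattice give a symmetric monoidal lift of $\Rep(H)$. For every other group, $\E_2$ is the most that one can have. Unlike the obstruction found in \cite{HY}, this one persists over complex cobordism.

\begin{thm}\label{thm:obstruction}
Suppose that $H$ is not a torus, and let $p\ge5$ be a prime. Then neither $\Rep(H)\otimes\Z_{(p)}$ nor $\Rep^\epsilon(H)\otimes\Z_{(p)}$ is the base change of an $MU_{(p)}$-linear $\E_3$-monoidal category. In particular, neither $\Rep(H)$ nor $\Rep^\epsilon(H)$ has an $\E_3$-monoidal lift to $\bS$ or to $MU$, even after inverting finitely many primes.
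\end{thm}

\begin{rmk}
With discrete coefficients, the description of $\Rep(H)$ by Whittaker sheaves is the geometric Casselman--Shalika equivalence. It is due to Frenkel, Gaitsgory and Vilonen \cite{FGV} in characteristic zero, and to Bezrukavnikov, Gaitsgory, Mirkovi\'c, Riche and Rider \cite{BGMRR} for modular coefficients. Sandvik \cite{Sandvik} has proved a Betti version, and reports on a motivic version by Cass, van den Hove and Scholbach. Nocera \cite{Nocera} has constructed a coherent fusion product on the spherical Hecke category.

The idea that Whittaker sheaves should also define $\Rep(H)$ over ring spectra is not ours. To our knowledge it goes back to Gaitsgory and Lurie, in connection with quantum groups \cite{Gaitsgory, LurieICM}, and Devalapurkar \cite{DevKu} discusses Langlands duality over $\bS$ conjecturally. We know of no earlier proof of Theorem \ref{thm:main} or Theorem \ref{thm:bialgebra}. The closest precedent for Theorem \ref{thm:obstruction} is \cite[Proposition A.1]{DevChrom}, which uses power operations to show that $SL_2$ has no flat lift to an $\E_4$-scheme over $\bS$ or $ku$ compatible with its projections to $\mathbb{A}^2$.
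\end{rmk}

We now describe the proofs. Following \cite{HY}, we produce an $\E_2$-algebra from an algebra over the operad of disks in $\bC$. To a disk $D$ we attach Whittaker sheaves on the part of the Beilinson--Drinfeld Grassmannian lying over $D$. These categories are not locally constant in $D$, because they remember the positions of points. We therefore let the points move over a simplex $\Delta^n$ and take a geometric realization in $n$. The main point is that this realization can be computed. In Section \ref{sec:whit} we express mapping spectra in terms of a sheaf on the parameter space, and in Section \ref{sec:fusion} we use that expression to shrink all of the points to one. Section \ref{sec:integers} identifies the result over $\Z$, using \cite{MV} and one theorem of \cite{BGMRR}. Section \ref{sec:ring} lifts the Weyl modules and the regular representation, and completes the proofs of Theorems \ref{thm:main} and \ref{thm:bialgebra}.

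Section \ref{sec:obstruction}, which proves Theorem \ref{thm:obstruction}, is independent of the others. It is modeled on the classical fact that $SL_2(\Z/p^2)\to SL_2(\F_p)$ does not split for $p\ge5$. An $\E_3$-monoidal lift would identify a split extension of $H(\F_p)$ by its Lie algebra with an extension in which a root element has order $p^2$.

Several questions remain.

\begin{qst}
Does $\Rep(SL_2)$ with its unsigned symmetry have an $\E_2$-monoidal lift to $\bS$?
\end{qst}

\begin{qst}
Is the $\E_2$-center of $\Rep_\bS(H)$, under suitable finiteness conditions, the category of $G[[z]]$-equivariant constructible sheaves of spectra on $\Gr$?
\end{qst}

\begin{qst}
Does Theorem \ref{thm:obstruction} hold at the primes $2$ and $3$?
\end{qst}

\subsection*{Notation and conventions}
\begin{enumerate}
\item Categories are $\infty$-categories unless they are called ordinary. We write $\mathrm{h}\cC$ for the homotopy category, $\hom$ for a mapping spectrum, and $\otimes$ for the smash product. Large categories are treated as small ones in a bigger universe.
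\item For an $\E_\infty$-ring $R$, we write $\Cat_R$ for the symmetric monoidal category of small, idempotent complete, $R$-linear stable categories. An $R$-linear $\E_n$-monoidal category is an $\E_n$-algebra in $\Cat_R$.
\item We fix a pinning of $G$, with maximal unipotent subgroup $N$, and let $\chi_0:N\to\mathbb{G}_a$ be the sum of the simple root coordinates. Coweights of $G$ are weights of $H$. For $\lambda$ dominant, $\Gr^\lambda$ is the corresponding $G[[z]]$-orbit in $\Gr=G((z))/G[[z]]$, and $\Gr^{\le\lambda}$ is its closure.
\item Sheaves are sheaves of $R$-modules on locally compact metrizable spaces of finite dimension, so equivalences are detected on stalks. We use the six operations and their coherence \cite{Volpe, HM}. If $f$ is a fiber bundle with manifold fibers, then $f^*$ has a left adjoint $f_\sharp=f_!(\omega_f\otimes-)$, which commutes with base change. If $f$ is a vector bundle, or the projection from a product with an interval, then $f^*$ is fully faithful and its image consists of the sheaves that are constant on each fiber.
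\end{enumerate}

\section{Whittaker Sheaves of Spectra}\label{sec:whit}

In this section and the next, $R$ is $\bS$ or $\Z$, and all constructions are compatible with the map $\bS\to\Z$. Whittaker sheaves are usually defined by means of an exponential local system, which does not exist in topology. In its place we use an extra real variable, a device of Tamarkin \cite{Tamarkin}. The outcome is a real analogue of the Kirillov model of Gaitsgory and Lysenko \cite{GL}.

\subsection{Beilinson--Drinfeld Grassmannians over a polytope}

By a \emph{base} we mean a compact convex polytope $S$, and maps of bases are affine. Let $x=(x_i)_{i\in I}$ be a finite family of continuous maps $S\to\bC$, and put $f_x=\prod_i(z-x_i)$. Pulling back the complex points of the Beilinson--Drinfeld Grassmannian \cite[\S3.1]{Zhu} from $\bC^I$ gives a space $\Gr_x$ over $S$, with fibers
$$G(\bC[z,f_{x(s)}^{-1}])/G(\bC[z])$$
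and with a base section $e$. The coordinates $z-x_i(s)$ identify a fiber with a product of copies of $\Gr$, one for each distinct point $x_i(s)$.

A closed subset of $\Gr_x$ is \emph{bounded} if it lies in the pullback of a closed subscheme that is projective over $\bC^I$. Enlarging $x$ gives closed embeddings of bounded subsets. For any subset $D\subset\bC$, let $\Gr_D(S)$ be the filtered union of the bounded subsets of the $\Gr_x$, where $x$ takes values in $D$. If $x$ and $x'$ have disjoint graphs, there is a factorization isomorphism $\Gr_x\times_S\Gr_{x'}\cong\Gr_{x\sqcup x'}$.

Recall the colored operad $\Disk$ of \cite[\S5.4.5]{HA}. Its colors are the open subsets of $\bC$ homeomorphic to $\bR^2$. It has one operation from $(D_1,\dots,D_n)$ to $D$ if the $D_i$ are disjoint subsets of $D$, and none otherwise.

\begin{cnstr}
Let $\cE_D(S)$ be the category of sheaves $F$ on $\Gr_D(S)\times\bR$, supported on $Y\times\bR$ for some bounded $Y$, such that
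$$F\star R_{[0,\infty)}\longrightarrow F\star R_{\{0\}}=F$$
is an equivalence. Here $\star$ is convolution along $\bR$ with compact supports. Since $\Gamma_c([0,\infty);R)=0$, every such sheaf satisfies
\begin{equation}\label{eq:tam}
\pi_!F=0,\qquad\text{where }\pi:Y\times\bR\to Y\text{ is the projection.}
\end{equation}
A sheaf $F$ on a bounded subset gives an object $F\boxtimes R_{[0,\infty)}$ of $\cE_D(S)$, which we again call $F$. We write $\delta$ for the object given by the constant sheaf on the section $e$.

For disjoint subsets $D_1,\dots,D_n$ of $D$, factorization and addition in $\bR$ define a map
$$(\Gr_{D_1}(S)\times\bR)\times_S\cdots\times_S(\Gr_{D_n}(S)\times\bR)\longrightarrow\Gr_D(S)\times\bR.$$
These maps are associative, unital, symmetric, and compatible with change of base. We write $F_1\boxtimes\cdots\boxtimes F_n$ for the $!$-pushforward of the external product over $S$. Convolution with $R_{[0,\infty)}$ is idempotent and commutes with these operations. The six functor formalism therefore makes $D\mapsto\cE_D(S)$ into a $\Disk$-algebra in $R$-linear stable categories, with unit $\delta$. It is contravariant in $S$ by pullback.
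\end{cnstr}

\subsection{Whittaker coinvariants}

Let $L_m$ be the vector bundle on $S$ of rational functions $g/f_x^m$, where $g$ is a polynomial of degree at most $m(|I|+1)$. Put
$$N_{x,k}=\exp\Big(\bigoplus_{\alpha>0}\mathfrak{g}_\alpha\otimes L_{k\,\mathrm{ht}(\alpha)}\Big).$$
This is a bundle of groups, pulled back from a smooth unipotent group scheme over $\bC^I$. The $N_{x,k}$ form a filtered system under inclusion, and their union over $k$ has fibers $N(\bC[z,f_{x(s)}^{-1}])$. Let $\chi(n)$ be the sum of the residues of $\chi_0(n)\,dz$ at the points of $\bC$. We let $N_{x,k}$ act on $\Gr_D(S)\times\bR$ by
$$n\cdot(L,t)=(nL,\ t+\re\chi(n)).$$
Every bounded subset is contained in one that is stable under $N_{x,k}$.

Let $a$ and $\pr$ be the action and projection maps, and let $\omega$ be the relative dualizing sheaf of $N_{x,k}\to S$. Since $\pr^*$ is fully faithful, equivariance is a property of a sheaf $F$, namely that $a^*F$ lies in the image of $\pr^*$. The inclusion of the equivariant objects into $\cE_D(S)$ has the left adjoint
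$$\Av_{x,k}F=a_\sharp\pr^*F=a_!(\omega\otimes\pr^*F).$$

\begin{dfn}
An object of $\cE_D(S)$ is \emph{null} if it is killed by $\Av_{x,k}$ for some $k$ and some family $x$ in $D$. Let $\cW_D(S)$ be the idempotent completion of the Verdier quotient of $\cE_D(S)$ by the null objects.
\end{dfn}

The kernels of the localizations $\Av_{x,k}$ form a filtered system, so
\begin{equation}\label{eq:homW}
\hom_{\cW}(F,F')\simeq\colim_{x,k}\ \hom_{\cE}(F,\Av_{x,k}F').
\end{equation}

\begin{lem}
The $\Disk$-algebra structure and the functoriality in $S$ descend to $\cW_D(S)$.
\end{lem}

\begin{proof}
Averaging commutes with base change, so pullback preserves null objects, as does enlarging $D$. It remains to show that $F\boxtimes F'$ is null whenever $F$ is. Suppose that $\Av_{x,k}F=0$, that $F$ is supported on an $N_{x,k}$-stable bounded subset $Y\subset\Gr_x$, and that $F'$ is supported on a bounded subset $Y'\subset\Gr_{x'}$. Here $x$ and $x'$ have disjoint graphs.

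The resultant of $f_x$ and $f_{x'}$ is invertible. For any $M$, there is thus a polynomial $h$, with coefficients continuous on $S$, such that $h\equiv1$ modulo $f_x^M$ and $h\equiv0$ modulo $f_{x'}^M$. The formula $\sigma(n)=\exp(h\log n)$ defines a continuous map from $N_{x,k}$ to $N'=N_{x\sqcup x',k'}$, for $k'$ large. A sufficiently deep congruence subgroup acts trivially on any given bounded subset. Hence, if $M$ is large, $\sigma(n)$ acts on $(Y\times_SY')\times\bR$ by
$$(L,L',t)\longmapsto(nL,\ L',\ t+\re\chi(n)).$$
Write $\Av'$ for averaging over $N'$. Then $\Av'((\Av_{x,k}F)\boxtimes F')$ is obtained by pulling $F\boxtimes F'$ back to the product with $N'\times_SN_{x,k}$, twisting by the dualizing sheaf, and pushing forward along $(n',n,w)\mapsto n'\sigma(n)w$. Take $n'\sigma(n)$ as a new variable in place of $n'$. Since $N_{x,k}$ is a vector bundle, the result is $\Av'(F\boxtimes F')$. This object therefore vanishes.
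\end{proof}

\subsection{The Whittaker coefficient}

We now compute maps into $\delta$. A point of $\Gr_x$ is a $G$-bundle on $\mathbb{A}^1$ trivialized away from $x(s)$. Each highest weight vector of $G$ then gives a meromorphic section of an associated vector bundle. Let $\overline{O}\subset\Gr_x$ be the closed subset where all of these sections are regular, let $O\subset\overline{O}$ be the open subset where they vanish nowhere, and put $\partial O=\overline{O}\setminus O$.

The space $O$ is the Beilinson--Drinfeld Grassmannian of $N$. The map $n\mapsto ne$ identifies it with the group of those $n\in\bigcup_kN_{x,k}$ with $n(\infty)=1$. The orbit $O_k=N_{x,k}\cdot e$ is thus closed in $O$, and is a bundle of affine spaces over $S$. Since $\chi$ vanishes on $N(\bC[z])$, it descends to a continuous function on $O$.

\begin{lem}\label{lem:stabilizer}
Let $Y\subset\Gr_x$ be bounded. For all large $k$, the set $Y\cap O$ lies in $O_k$, and $\chi$ is nonzero on the stabilizer in $N_{x,k}$ of each point of $Y\cap\partial O$.
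\end{lem}

\begin{proof}
We may work with a closed subscheme $Y$ that is projective over $\bC^I$. Each of the two conditions defines an increasing sequence of constructible subsets. Since $\bC$ is uncountable, it is enough to show that each point satisfies the relevant condition for some $k$. This is clear for points of $O$.

Let $L\in\partial O$. Its component at each $x_i(s)$ lies in an orbit $N((z))z^\nu$. Regularity of the sections says that $\langle\eta,\nu\rangle\le0$ for all dominant weights $\eta$ of $G$, and at some point $\nu\neq0$. Such a $\nu$ is not dominant, so $\langle\alpha,\nu\rangle<0$ for a simple root $\alpha$. Then $\exp(z^{-1}\mathfrak{g}_\alpha)$ fixes $z^\nu$, and $\chi$ is nonzero on this subgroup. Conjugating, we find an element of $N((z))$ with $\chi\ne0$ that fixes this component of $L$. Approximate it by an element of $N(\bC[z,f_{x(s)}^{-1}])$ that is close to $1$ at the other points.
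\end{proof}

Let $\Omega=\{(L,t):L\in O,\ t>\re\chi(L)\}$, and let $q:\Omega\to S$ be the projection. For $F\in\cE_D(S)$, define a sheaf on $S$ by
$$\Phi(F)=q_!(F|_\Omega)[1].$$
The set $\Omega$ is stable under the groups $N_{x,k}$, so $\Phi(F)\to\Phi(\Av_{x,k}F)$ is an equivalence. Hence $\Phi$ is defined on $\cW_D(S)$. It commutes with pullback in $S$ and with enlarging $D$.

Suppose that $F$ is a sheaf on a bounded subset. The intersection $[0,\infty)\cap(\re\chi,\infty)$ is an open ray where $\re\chi\ge0$, and a closed ray elsewhere. Integrating over $t$ first therefore gives
\begin{equation}\label{eq:Phi}
\Phi(F)\simeq q_!\big(F|_{O\cap\{\re\chi\ge0\}}\big),
\end{equation}
where $q$ again denotes the projection to $S$. In particular $\Phi(\delta)$ is the constant sheaf $R_S$.

\begin{prop}\label{prop:coefficient}
For every $F\in\cW_D(S)$, the functor $\Phi$ induces an equivalence
$$\hom_{\cW}(F,\delta)\xrightarrow{\ \sim\ }\hom(\Phi(F),R_S).$$
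\end{prop}

\begin{proof}
We may assume that $F\in\cE_D(S)$. Choose any $x$ such that $F$ is supported on a bounded subset $Y\subset\Gr_x$, and any $k$ as in Lemma \ref{lem:stabilizer}. By \eqref{eq:homW}, it suffices to show that $\Phi$ induces an equivalence from $\hom_\cE(F,\Av_{x,k}\delta)$ to $\hom(\Phi(F),R_S)$.

Choose an $N_{x,k}$-stable bounded subset $X\supset Y\cup O_k$ that is pulled back from a subscheme over $\bC^I$. Let $j:O_k\times\bR\to X\times\bR$ be the inclusion. The fibers of $N_{x,k}\to O_k$ are affine spaces, so
$$\Av_{x,k}\delta\simeq j_!W,\qquad W=\omega_{O_k/S}\otimes R_{\{t\ge\re\chi\}}.$$
The sheaf $W$ is the $*$-extension of $q^!R_S[-1]$ from the open subset $\Omega\cap(O_k\times\bR)$. Since $Y\cap O\subset O_k$, adjunction gives
$$\hom(F,j_*W)\simeq\hom(\Phi(F),R_S).$$
The composite of this equivalence with the map induced by $j_!W\to j_*W$ is the map in question. So we must show that $\hom(F,C)=0$, where $C$ is the cofiber of $j_!W\to j_*W$. Note that $C$ is equivariant and is supported on $\partial O\times\bR$.

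Let $X'\subset X$ be the set of points on whose stabilizer $\chi$ is nonzero. Both $X'$ and $X\cap\partial O$ are pulled back from $N_{x,k}$-stable constructible sets. We may therefore filter $X$ by finitely many stable closed subsets, in such a way that each successive difference $Z$ is contained in or disjoint from each of these two sets. Let $i:Z\times\bR\to X\times\bR$ be the inclusion. It suffices to see that $\hom(i^*F,i^!C)=0$ for each $Z$.

If $Z$ is disjoint from $\partial O$, then $i^!C=0$. If $Z\subset\partial O\setminus X'$, then $Z$ is disjoint from $Y$ by the choice of $k$, and $i^*F=0$. Finally, suppose that $Z\subset X'$. The stabilizer of a point $L\in Z$ contains a one-parameter subgroup acting simply transitively on $\{L\}\times\bR$. The equivariant sheaf $i^!C$ is therefore constant on each of these lines, and so has the form $\pi^!C'$. Then $\hom(i^*F,\pi^!C')=\hom(\pi_!i^*F,C')$, which vanishes by \eqref{eq:tam}.
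\end{proof}

\section{The \texorpdfstring{$\E_2$}{E2} Fusion Product}\label{sec:fusion}

We now cut $\cW_D(S)$ down to a subcategory generated by smooth projective families, and extract an $\E_2$-algebra from it. As in \cite[\S3]{HY}, the tool is the following theorem of Lurie.

\begin{thm}[{\cite[Example 5.4.5.3 and Theorem 5.4.5.9]{HA}}]\label{thm:lurie}
In any symmetric monoidal category, the $\E_2$-algebras form a full subcategory of the $\Disk$-algebras. It consists of those $A$ for which $A(D)\to A(D')$ is an equivalence for every inclusion of disks $D\subset D'$.
\end{thm}

\subsection{Hecke operators}

For each dominant coweight $\lambda$, fix a $G[[z]]$-equivariant projective resolution of singularities $Z_\lambda\to\Gr^{\le\lambda}$ that is an isomorphism over $\Gr^\lambda$. Let $y:S\to D$ be continuous. The trivializations of a $G$-bundle on the formal disk at $y$ form a $G[[z]]$-torsor on $\Gr_D(S)$. Let $p_1:Z_{\lambda,y}\to\Gr_D(S)$ be the associated bundle with fiber $Z_\lambda$. A point of $Z_{\lambda,y}$ determines a modification of the $G$-bundle at $y$, which gives a second map $p_2:Z_{\lambda,y}\to\Gr_D(S)$.

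Over bounded subsets, $p_1$ is a bundle of closed manifolds and $p_2$ is proper. The correspondence preserves boundedness in both directions. We obtain endofunctors of $\cE_D(S)$,
$$T_{\lambda,y}=p_{2!}\,p_1^*\qquad\text{and}\qquad T^L_{\lambda,y}=p_{1\sharp}\,p_2^*,$$
of which the second is left adjoint to the first. The adjunction is compatible with pullback in $S$. Both $p_1$ and $p_2$ are $N_{x,k}$-equivariant, so both functors commute with averaging, and the adjunction descends to $\cW_D(S)$.

A \emph{word} is a finite sequence $w=((\lambda_1,y_1),\dots,(\lambda_m,y_m))$. Put
$$T_w=T_{\lambda_m,y_m}\cdots T_{\lambda_1,y_1}\qquad\text{and}\qquad F_w=T_w\delta.$$
Thus $F_w$ is the pushforward of the constant sheaf from a twisted product of the $Z_{\lambda_i}$. If $w$ and $w'$ lie in disjoint subsets of $\bC$, factorization gives $F_w\boxtimes F_{w'}\simeq F_{ww'}$.

\begin{dfn}
Let $\cC_D(S)\subset\cW_D(S)$ be the thick subcategory generated by the $F_w$. Then $D\mapsto\cC_D(S)$ is a $\Disk$-algebra in $\Cat_R$, contravariant in $S$. We write $\cR_R=\cC_{\{0\}}(*)$.
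\end{dfn}

Let $T_{w'}^L$ be the left adjoint of $T_{w'}$, and put $\cK_{w,w'}=\Phi(T^L_{w'}F_w)$. This is a sheaf on $S$ whose formation commutes with pullback. Proposition \ref{prop:coefficient} gives an equivalence
\begin{equation}\label{eq:K}
\hom(F_w,F_{w'})\simeq\hom(\cK_{w,w'},R_S),
\end{equation}
natural in $S$ and $D$. In particular, enlarging $D$ is fully faithful on $\cC_D(S)$. If $D=\{d\}$ is a point then $\cK_{w,w'}$ is constant, so $\cC_{\{d\}}(S)\simeq\cC_{\{d\}}(*)\simeq\cR_R$.

\begin{lem}\label{lem:finite}
The mapping spectra of $\cR_\bS$ are finite, and $\cR_\bS\otimes\Z\to\cR_\Z$ is an equivalence.
\end{lem}

\begin{proof}
Over a point, $T^L_{w'}F_w$ is the pushforward of an invertible sheaf along an algebraic map from a projective variety to $\Gr$. By \eqref{eq:Phi}, $\cK_{w,w'}$ is the compactly supported cohomology of this sheaf on a locally closed semialgebraic subset. A triangulation shows that it is a perfect $R$-module, compatible with extension of scalars. By \eqref{eq:K}, the same holds for $\hom(F_w,F_{w'})$. Both claims follow, because the $F_w$ generate.
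\end{proof}

\subsection{Shrinking a disk}

Let $D$ be a disk and $d\in D$. Choose a homeomorphism $(D,d)\cong(\bR^2,0)$, and let $h_\tau:D\to D$ correspond to multiplication by $\tau\in[0,1]$. A word $w$ over $S$ gives a word $hw$ over $S\times[0,1]$, with positions $(s,\tau)\mapsto h_\tau(y_i(s))$. Let
$$\cC^h_D(S)\subset\cC_D(S\times[0,1])$$
be the thick subcategory generated by the $F_{hw}$. Write $r_\tau$ for restriction to $S\times\{\tau\}$.

\begin{prop}\label{prop:cylinder}
The functor $r_1:\cC^h_D(S)\to\cC_D(S)$ is an equivalence.
\end{prop}

\begin{proof}
The image contains the generators, so we must check full faithfulness on generators. Put $\cK=\cK_{hw,hw'}$. By \eqref{eq:K}, the claim is that restriction is an equivalence
$$\hom(\cK,R_{S\times[0,1]})\longrightarrow\hom(\cK_{w,w'},R_S).$$

Fix $s\in S$ and a closed interval $J\subset(0,1]$. The maps $h_\tau$ are injective for $\tau>0$. Along $\{s\}\times J$, any two of the positions in $hw$ and $hw'$ are therefore always equal or always distinct. Factorization and translation of coordinates identify the Grassmannian over $\{s\}\times J$ with $J\times\Gr\times\cdots\times\Gr$. Under this identification the section $e$, the Hecke correspondences, the subset $O$ and the function $\chi$ are all constant along $J$. Hence $\cK$ is constant on $\{s\}\times J$. It follows that the restriction of $\cK$ to $S\times(0,1]$ is the pullback of $\cK_{w,w'}$.

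Let $j:S\times(0,1]\to S\times[0,1]$ be the inclusion. The map $R\to j_*R$ is an equivalence, so
$$\hom(\cK,R_{S\times[0,1]})\simeq\hom(j^*\cK,R_{S\times(0,1]})\simeq\hom(\cK_{w,w'},R_S).\qedhere$$
\end{proof}

We now force homotopy invariance in $S$ by the usual singular construction (compare \cite[\S2.3]{MoVo}). Define
$$A_R(D)=|\cC_D(\Delta^\bullet)|,$$
where the geometric realization is taken in $\Cat_R$. Sifted colimits of algebras are computed on underlying objects, so $A_R$ is a $\Disk$-algebra.

\begin{thm}\label{thm:E2}
For each disk $D$ and each $d\in D$, the functor $\cC_{\{d\}}(*)\to A_R(D)$ is an equivalence. Consequently $\cR_R$ is an $R$-linear $\E_2$-monoidal category, and the equivalence $\cR_\bS\otimes\Z\simeq\cR_\Z$ is $\E_2$-monoidal.
\end{thm}

\begin{proof}
The simplicial object $\cC_{\{d\}}(\Delta^\bullet)$ is constant. We must therefore show that the inclusion $i:\cC_{\{d\}}(S)\to\cC_D(S)$ induces an equivalence on realizations.

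The functor $r_0$ carries $\cC^h_D(S)$ into the full subcategory $\cC_{\{d\}}(S)$. Proposition \ref{prop:cylinder} gives a functor
$$\psi=r_0r_1^{-1}:\cC_D(S)\longrightarrow\cC_{\{d\}}(S),$$
natural in $S$. Pullback along $S\times[0,1]\to S$ carries $\cC_{\{d\}}(S)$ into $\cC^h_D(S)$, which shows that $\psi i\simeq\mathrm{id}$.

The two inclusions $\Delta^\bullet\to\Delta^\bullet\times[0,1]$ are cosimplicially homotopic, by means of the graphs of the simplicial maps $\Delta^n\to\Delta^1$. Thus the two maps
$$r_0,r_1:|\cC_D(\Delta^\bullet\times[0,1])|\longrightarrow|\cC_D(\Delta^\bullet)|$$
are homotopic. Composing with $r_1^{-1}$, we find that $i\psi\simeq\mathrm{id}$ on realizations.

This proves the first claim. It follows that $A_R$ inverts inclusions of disks, so Theorem \ref{thm:lurie} applies. The last claim holds because $A_\bS\otimes\Z\to A_\Z$ is a map of $\Disk$-algebras.
\end{proof}

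\begin{dfn}
We define $\Rep_\bS(H)$ to be the $\E_2$-monoidal category $\cR_\bS$.
\end{dfn}

\section{Base Change to the Integers}\label{sec:integers}

In this section $R=\Z$. Our goal is the following theorem.

\begin{thm}\label{thm:integers}
There is an equivalence $\Rep^\epsilon(H)\simeq\cR_\Z$ of $\Z$-linear $\E_2$-monoidal categories.
\end{thm}

We first recall some representation theory \cite[II.4, II.A, II.B]{Jantzen}. Let $\Delta_\Z(\lambda)$ and $\nabla_\Z(\lambda)$ be the Weyl module and the induced module of highest weight $\lambda$. Then
\begin{equation}\label{eq:orth}
\hom(\Delta_\Z(\lambda),\nabla_\Z(\mu))\simeq\begin{cases}\Z&\text{if }\lambda=\mu,\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $\Gamma$ be a finite set of dominant weights that is closed downward in the dominance order. The $\Delta_\Z(\lambda)$ with $\lambda\in\Gamma$ generate the same thick subcategory $\Rep_\Gamma$ as the $\nabla_\Z(\lambda)$ with $\lambda\in\Gamma$. It consists of the complexes whose cohomology has all its dominant weights in $\Gamma$.

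Let $\Lat$ be the ordinary category of representations of $H$ on finitely generated free abelian groups, with the signed symmetry. It is an exact category with bounded derived category $\Rep^\epsilon(H)$. The geometric Satake equivalence \cite{MV} gives an exact functor $V\mapsto\cS_V$ from $\Lat$ to $G[[z]]$-equivariant perverse sheaves on $\Gr$. It carries $\Delta_\Z(\lambda)$ to
$$\mathcal{J}_!(\lambda)={}^p\mathcal{H}^0\big(j_{\lambda!}\Z[\dim\Gr^\lambda]\big),$$
where $j_\lambda$ is the inclusion of $\Gr^\lambda$ \cite[Proposition 13.1]{MV}. Passing to complexes, we get an exact functor $\mathsf{s}:\Rep(H)\to\cW_{\{0\}}(*)$.

The sheaves $\cS_V$ and the sheaves $F_w$ generate the same thick subcategory of sheaves on $\Gr$, namely the bounded complexes with bounded support that are constructible along the orbits. Indeed, the orbits are simply connected, and for each $\lambda$ both families contain a sheaf supported on $\Gr^{\le\lambda}$ whose restriction to $\Gr^\lambda$ is a shift of $\Z$. Hence $\mathsf{s}$ takes values in $\cR_\Z$, and its image generates $\cR_\Z$.

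The next lemma is a case of the geometric Casselman--Shalika formula. We deduce it from \cite{BGMRR} in Appendix \ref{app:CS}.

\begin{lem}\label{lem:CS}
If $\lambda\neq0$, then $\Phi(\mathcal{J}_!(\lambda))=0$.
\end{lem}

\begin{cor}\label{cor:unit}
For every $V\in\Rep(H)$, the map $\hom(V,\Z)\to\hom(\mathsf{s}V,\delta)$ is an equivalence.
\end{cor}

\begin{proof}
It suffices to take $V=\Delta_\Z(\lambda)$. For $\lambda=0$ the map is the identity of $\Z$. Otherwise both sides vanish, by \eqref{eq:orth}, Proposition \ref{prop:coefficient} and Lemma \ref{lem:CS}.
\end{proof}

\begin{lem}\label{lem:braided}
The functor $\mathsf{s}:\Lat\to\mathrm{h}\cR_\Z$ admits a braided monoidal structure.
\end{lem}

\begin{proof}
We recall the construction of the tensor structure in \cite[\S\S5--6]{MV}; see also \cite[\S5.4]{Zhu}. A finite family $(V_i)_{i\in I}$ in $\Lat$ determines a fusion sheaf on the Beilinson--Drinfeld Grassmannian over $\bC^I$, which we normalize to be perverse on each fiber. Given an ordering of $I$, it is the pushforward of the twisted product of the $\cS_{V_i}$. Its restriction to a diagonal is the fusion sheaf of the corresponding tensor products. On a locus where groups of points are disjoint, it is the external product of their fusion sheaves. These isomorphisms are compatible with composition and with permutations of $I$. The symmetry that occurs here is the one for which total cohomology obeys the Koszul sign rule, and this is the symmetry of $\Lat$.

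Let $\Lat_D(S)=\Map(S,D)\otimes\Lat$ be the coproduct, in symmetric monoidal categories, of one copy of $\Lat$ for each continuous map $S\to D$. Explicitly, it is the filtered colimit of the products $\Lat^x$ over finite subsets $x\subset\Map(S,D)$. Taking unions of families makes $D\mapsto\Lat_D(S)$ into a $\Disk$-algebra. By the previous paragraph, pulling back fusion sheaves to $S$ is a map of $\Disk$-algebras in ordinary categories
$$\Lat_D(S)\longrightarrow\mathrm{h}\cW_D(S),$$
natural in $S$.

This map lands in $\mathrm{h}\cC_D(S)$. To see this, note that the twisted product is an exact functor of each equivariant complex. The orbits have connected stabilizers, so the equivariant constructible derived category is generated by the pushforwards of $\Z$ from the $Z_\lambda$. On these generators the twisted product gives the $F_w$.

We obtain a map of $\Disk$-algebras $|\Lat_D(\Delta^\bullet)|\to\mathrm{h}A_\Z(D)$. Its source is $\mathrm{Sing}(D)\otimes\Lat$. Since $D$ is contractible, the fold map identifies the source with the constant $\Disk$-algebra defined by the symmetric monoidal category $\Lat$. Theorem \ref{thm:lurie} now gives an $\E_2$-monoidal functor $\Lat\to\mathrm{h}\cR_\Z$, whose underlying functor is $\mathsf{s}$.
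\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integers}]
Let $V,W\in\Lat$. By Lemma \ref{lem:braided}, the object $\mathsf{s}W$ has dual $\mathsf{s}(W^\vee)$. Corollary \ref{cor:unit} gives
$$\hom(\mathsf{s}V,\mathsf{s}W)\simeq\hom(\mathsf{s}(V\otimes W^\vee),\delta)\simeq\hom(V\otimes W^\vee,\Z),$$
which has no positive homotopy groups. The $\mathsf{s}V$ therefore span an ordinary additive category inside $\cR_\Z$, closed under the tensor product. Thus Lemma \ref{lem:braided} makes $\mathsf{s}:\Lat\to\cR_\Z$ itself $\E_2$-monoidal. It is also $\Z$-linear, as this is automatic for additive functors of ordinary additive categories.

This structure extends to bounded complexes in $\Lat$, which form the free stable category on the additive category $\Lat$. Since $\mathsf{s}$ kills acyclic complexes, it descends to $\Rep^\epsilon(H)$. Every object of $\Rep^\epsilon(H)$ is dualizable, so Corollary \ref{cor:unit} implies that $\mathsf{s}$ is fully faithful. Its source is idempotent complete and its image generates, so it is an equivalence.
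\end{proof}

\section{Weyl Modules and the Coordinate Ring}\label{sec:ring}

Write $\cR=\Rep_\bS(H)$ and $\cV=\mathrm{Ind}(\cR)$. For $X\in\cV$, let $X_\Z\in\mathrm{Ind}(\Rep^\epsilon(H))$ be its base change. We will repeatedly use that a bounded below spectrum with no homology is zero. In particular, by Lemma \ref{lem:finite}, base change is conservative on $\cR$.

\subsection{Weyl modules over the sphere}

Let $\cR_\Gamma\subset\cR$ consist of the objects $X$ with $X_\Z\in\Rep_\Gamma$.

\begin{prop}\label{prop:weyl}
The modules $\Delta_\Z(\lambda)$ and $\nabla_\Z(\lambda)$ lift to objects $\Delta(\lambda)$ and $\nabla(\lambda)$ of $\cR$. The spectrum $\hom(\Delta(\lambda),\nabla(\mu))$ is $\bS$ if $\lambda=\mu$ and is zero otherwise. Each of the two families, with $\lambda\in\Gamma$, generates $\cR_\Gamma$.
\end{prop}

\begin{proof}
Suppose that lifts have been chosen for $\lambda\in\Gamma$. Their mapping spectra are finite and have known homology. This gives the stated formula, and shows that each family is an exceptional collection. The subcategory generated by either family is therefore admissible: its inclusion has both adjoints, given by finitely many mutations. The projections to its left and right orthogonals commute with base change. They kill any $X$ with $X_\Z\in\Rep_\Gamma$, so this subcategory is $\cR_\Gamma$.

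We construct the lifts by induction. Given $\lambda$, let $\Gamma=\{\mu:\mu<\lambda\}$ and let $w$ be the word $(\lambda,0)$. Modulo $\Rep_\Gamma$, the base change of $F_w[\dim\Gr^\lambda]$ is equivalent to $\Delta_\Z(\lambda)$ and to $\nabla_\Z(\lambda)$. By \eqref{eq:orth}, its projections to the left and right orthogonals of $\cR_\Gamma$ are the required lifts.
\end{proof}

Note that $\Delta(0)=\nabla(0)$ is the unit $\mathbf{1}$. For $X\in\cV$, put $m_\lambda(X)=\hom(\Delta(\lambda),X)$. By Proposition \ref{prop:weyl}, $X$ is the filtered colimit over $\Gamma$ of finite extensions of the objects $\nabla(\lambda)\otimes m_\lambda(X)$ with $\lambda\in\Gamma$. Hence $X$ lies in $\cR$ if the spectra $m_\lambda(X)$ are finite and almost all zero.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:finite} and Theorems \ref{thm:E2} and \ref{thm:integers}, only dualizability remains. Let $X,Y\in\cR$, and let $[X,-]$ be the right adjoint of $-\otimes X$ on $\cV$. The spectra $m_\lambda([X,Y])=\hom(\Delta(\lambda)\otimes X,Y)$ are finite, and their homology vanishes for almost all $\lambda$. So $[X,Y]$ lies in $\cR$, and its formation commutes with base change. The map $Y\otimes[X,\mathbf{1}]\to[X,Y]$ is an equivalence after base change, and hence is an equivalence.
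\end{proof}

Call $X\in\cV$ \emph{connective} if every $m_\lambda(X)$ is connective. The connective objects are generated by the $\nabla(\lambda)$ under colimits and extensions. By Mathieu's theorem \cite{Mathieu}, the tensor product $\nabla_\Z(\lambda)\otimes\nabla_\Z(\mu)$ has a filtration by induced modules modulo every prime. The finite spectra $m_\nu(\nabla(\lambda)\otimes\nabla(\mu))$ therefore have homology only in degree $0$. It follows that connective objects are closed under tensor products. Every object of $\cR$ is a shift of a connective object, and base change detects equivalences between such shifts.

\subsection{The regular representation}

We lift the regular representation by viewing $H$ as a torus bundle over the open orbit in a product of two flag varieties. A similar colimit formula for $\cO(H)$ appears in \cite{ABG}. We use the $\E_2$-structure through the fact that a tensor product of two algebras in $\cV$ is again an algebra.

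\begin{prop}\label{prop:regular}
There is a connective $\E_1$-algebra $\cO$ in $\cV$ such that $\cO_\Z$ is the algebra $\cO(H)$ with its regular action.
\end{prop}

\begin{proof}
Choose a basis $\lambda_1,\dots,\lambda_r$ of the weight lattice which consists of regular dominant weights, at most one of them odd. To find one, extend a primitive regular dominant weight $\lambda_1$ to a basis, adjust parities by elementary operations, and add large even multiples of $\lambda_1$ to the other vectors. For $n\in\Z^r$, write $\lambda_n=\sum n_i\lambda_i$.

We first lift the multi-homogeneous coordinate ring of the flag variety. Consider the monoidal category of $\bN^r$-graded objects $X$ of $\cV$ with $X_n\in\mathrm{Ind}(\cR_{\le\lambda_n})$. It has a localization
$$(LX)_n=\nabla(\lambda_n)\otimes m_{\lambda_n}(X_n),$$
whose kernel consists of the objects with $X_n\in\mathrm{Ind}(\cR_{<\lambda_n})$. The kernel is a two-sided ideal, as one sees from weights over $\Z$. So $L$ carries algebras to algebras \cite[Proposition 2.2.1.9]{HA}. Let $T_i$ be the tensor algebra on $\nabla(\lambda_i)$, graded by the $i$th factor of $\bN^r$, and put
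$$\cA=L(T_1\otimes\cdots\otimes T_r).$$
Then $\cA_n\simeq\nabla(\lambda_n)$. Over $\Z$ no signs occur in this tensor product, because at most one $\lambda_i$ is odd. Multiplication of sections thus gives an algebra map from $(T_1\otimes\cdots\otimes T_r)_\Z$ to $\bigoplus_n\Gamma(H/B,\mathcal{L}_{\lambda_n})$. Here $B$ is a Borel subgroup and $\mathcal{L}_\lambda$ is the line bundle with sections $\nabla_\Z(\lambda)$. The map is an $L$-equivalence with local target, so it identifies $\cA_\Z$ with this ring.

Let $\cA'$ be defined in the same way from the dual weights $\lambda_i^*=-w_0\lambda_i$. Regard $\cB=\cA\otimes\cA'$ as a connective algebra graded by $\Z^r\times\Z^r$. The ring $\cB_\Z$ is the multi-homogeneous coordinate ring of $H/B\times H/B$, with its product twisted by a sign bicharacter. This bicharacter is trivial on $\Z^r\times0$.

Let $c_i$ generate the invariants in $\nabla_\Z(\lambda_i)\otimes\nabla_\Z(\lambda_i^*)$. By the Hurewicz theorem, $c_i$ lifts to a homogeneous map $\mathbf{1}\to\cB$. Define $\cB[c^{-1}]$ by pushing out, in graded algebras, along the maps $\mathbf{1}[c_i]\to\mathbf{1}[c_i^{\pm1}]$. This is a colimit of connective algebras, and so it is connective.

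The pushout commutes with base change. In $\cB_\Z$ the $c_i$ are central up to sign, so there it is the ordinary localization. The product of the $c_i$ is a section of an ample line bundle on $H/B\times H/B$, and its nonvanishing locus is the open orbit $H/T$, where $T$ is a maximal torus. Therefore
$$\cB_\Z[c^{-1}]_{(n,0)}=\Gamma(H/T,\mathcal{L}_{\lambda_n}).$$
The sum of these modules over $n\in\Z^r$ is the algebra $\cO(H)$. We may thus take $\cO=\bigoplus_n\cB[c^{-1}]_{(n,0)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bialgebra}]
For $X\in\cV$, put $U(X)=\hom(\mathbf{1},X\otimes\cO)$. Then $U(X)\otimes\Z$ is the underlying complex of $X_\Z$. If $X\in\cR$ then $U(X)$ is bounded below, and hence finite. In particular $U(\mathbf{1})\simeq\bS$, and the spectra $U(\Delta(\lambda))$ and $U(\nabla(\lambda))$ are finite wedges of copies of $\bS$.

For $X\in\cR$, the map $U(X)\otimes\cO\to X\otimes\cO$ is an equivalence, since this holds after base change and both sides are shifts of connective objects. So $\cO$ is a compact generator of the category of right $\cO$-modules in $\cV$, with endomorphism ring $\bS$. That category is therefore $\Sp$. The left action of $\cV$ on it is a monoidal functor
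$$\cV\longrightarrow\mathrm{Fun}^L(\Sp,\Sp)\simeq\Sp,$$
whose underlying functor is $U$. After base change this is the monoidal functor $V\mapsto(V\otimes\cO(H))^H$, which is the forgetful functor.

Since $U$ preserves compact objects, its right adjoint $U^R$ preserves colimits and commutes with base change. The comonad $UU^R$ is then a coalgebra in lax monoidal, colimit preserving endofunctors of $\Sp$. Evaluation at $\bS$ identifies such functors with $\E_1$-rings, and composition with the smash product. Hence $\cO_\bS(H)=UU^R(\bS)$ is a bialgebra. Its base change is the bialgebra of the forgetful functor, namely $\cO(H)$.

Finally, $m_\lambda(U^R\bS)$ is the dual of $U(\Delta(\lambda))$, so $U^R\bS$ is connective. Then $\cO_\bS(H)$ is connective too. Its homology is free and concentrated in degree $0$, so it is a wedge of copies of $\bS$.
\end{proof}

\section{Obstructions to an \texorpdfstring{$\E_3$}{E3} Lift}\label{sec:obstruction}

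Fix a prime $p\ge5$. We prove Theorem \ref{thm:obstruction} by passing to a ring with only two homotopy groups.

Let $\ell$ be the $p$-complete connective Adams summand. Its truncation $\tau_{\le2p-2}\ell$ is a square-zero extension of $\Z_p$ by $\Z_p[2p-2]$ \cite[Corollary 7.4.1.28]{HA}. Pushing out this extension along $\Z_p\to\F_p$ gives an $\E_\infty$-ring $E$ under $\ell$, with $\pi_0E=\Z_p$ and $\pi_{2p-2}E=\F_p\{v_1\}$. It sits in a pullback square
\begin{equation}\label{eq:square}
\begin{tikzcd}
E\arrow[r]\arrow[d]&\Z_p\arrow[d,"\iota"]\\
\Z_p\arrow[r,"\kappa"]&\Z_p\oplus\F_p[2p-1],
\end{tikzcd}
\end{equation}
in which $\iota$ is the zero derivation and $\kappa$ is the $k$-invariant. Let $\Lambda=\F_p\oplus\F_p[2p-1]$ be the trivial square-zero extension. We also write $\iota$ and $\kappa$ for the induced maps $\Z_p\to\Lambda$, and we indicate base change along them by subscripts.

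The map $MU\to\Z_p$ lifts to an $\E_\infty$-map $MU\to E$. Indeed, the cotangent complex of $MU$ is $MU\otimes\Sigma^2ku$ \cite{BM05}, so the obstruction lies in $\HH^{2p-1}(\Sigma^2ku;\F_p)=0$. It is therefore enough to rule out an $E$-linear lift.

\subsection{Points of smooth \texorpdfstring{$\E_3$}{E3}-algebras}

Call an $\E_3$-$\Lambda$-algebra $P$ \emph{smooth} if $P\otimes_\Lambda\F_p$ is the coordinate ring of a smooth affine $\F_p$-scheme $X_P$.

\begin{lem}\label{lem:J}
There is a contravariant functor $J$, from the homotopy category of smooth $\E_3$-$\Lambda$-algebras to sets, with natural surjections
$$\pi_0\Map(P,\Lambda)\longrightarrow J(P)\longrightarrow X_P(\F_p)$$
and with the following properties.
\begin{enumerate}
\item The fiber of $J(P)$ over $x$ is a torsor under the tangent space $T_xX_P$, naturally in $P$.
\item The map $J(P\otimes_\Lambda P')\to J(P)\times J(P')$ is bijective, and $J(\Lambda)$ is a point.
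\item If $X_P$ has dimension $1$, then $J(P)=\pi_0\Map(P,\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $\Map(P,\F_p)$ is the set $X_P(\F_p)$. Fix a point $x$ of it, at which $X_P$ has dimension $n$. Let $B$ be the threefold bar construction on $\cO(X_P)$, augmented at $x$. By \cite{BM11}, the homotopy classes of $\E_3$-derivations from $P$ to $\F_p[m]$ form the reduced cohomology group of $B$ in degree $m+3$.

\'Etale coordinates at $x$ show that $B$ is the free simplicial commutative $\F_p$-algebra on $T_x^*X_P[3]$. So it is the algebra of chains on $K(\Z^n,3)$. A map of such free algebras is determined up to homotopy by its effect on $\pi_3$. Thus a map of smooth algebras acts on $B$ as the map of Eilenberg--Mac Lane spaces given by any integral lift of its differential.

The map $\Lambda\to\F_p$ is a square-zero extension of $\Lambda$-algebras by $\F_p[2p-1]$. The obstruction to lifting $x$ therefore lies in $\HH^{2p+3}(K(\Z^n,3);\F_p)$. If it vanishes, the homotopy classes of lifts form a torsor under $\HH^{2p+2}(K(\Z^n,3);\F_p)$. By Cartan's computation \cite{Cartan}, in this range the cohomology is the free graded commutative algebra on classes $u_j$, $\mathcal{P}^1u_j$ and $\beta\mathcal{P}^1u_j$, of degrees $3$, $2p+1$ and $2p+2$. Since $3\nmid2p+3$, the obstruction group is zero. Moreover, $\beta\mathcal{P}^1$ naturally identifies $\HH^3=T_xX_P$ with the quotient of $\HH^{2p+2}$ by the decomposable classes.

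Define $J(P)$ by identifying two lifts of $x$ when their difference is decomposable. Then (1) holds. Property (2) follows, because the tangent space of a product is the product of the tangent spaces. For $n=1$ there are no decomposable classes of degree $2p+2$, which gives (3).
\end{proof}

By (2), the sets $J(\cO(Q)_\iota)$ and $J(\cO(Q)_\kappa)$ are groups for every smooth affine group scheme $Q$ over $\Z_p$. We denote them by $J_\iota(Q)$ and $J_\kappa(Q)$. By (1), each is an extension of $Q(\F_p)$ by the additive group $\mathrm{Lie}(Q_{\F_p})$. Each receives a homomorphism from $Q(\Z_p)$. Since $\iota$ factors through $\F_p$, the first extension is split:
\begin{equation}\label{eq:split}
J_\iota(Q)\cong\mathrm{Lie}(Q_{\F_p})\rtimes Q(\F_p),
\end{equation}
with the adjoint action. The second extension need not be.

\begin{prop}\label{prop:order}
The image of $1\in\mathbb{G}_a(\Z_p)$ in $J_\kappa(\mathbb{G}_a)$ has order $p^2$.
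\end{prop}

\begin{proof}
The group has order $p^2$, so we must show that $p$ has nonzero image. Let $\bS[s]=\Sigma^\infty_+\bN$, and let $e_n:\bS[s]\to\Z_p$ send $s$ to $n$. By Lemma \ref{lem:J}(3), $J_\kappa(\mathbb{G}_a)$ is the set of homotopy classes of $\E_3$-maps $\bS[s]\to\Lambda$, and the image of $n$ is $\kappa e_n$.

Suppose that $\kappa e_p\simeq\kappa e_0$. We have $\kappa e_0\simeq\iota e_0$ because $e_0$ factors through $\bS$, and $\iota e_0\simeq\iota e_p$ because $\iota$ factors through $\F_p$. So $\kappa e_p\simeq\iota e_p$ as maps to $\Lambda$. The lower right corner of \eqref{eq:square} is $\Z_p\times_{\F_p}\Lambda$, and mapping spaces into $\Z_p$ and $\F_p$ are discrete. The two maps are therefore homotopic as maps to that corner as well. We obtain an $\E_3$-map
$$\bS[s]\longrightarrow E,\qquad s\longmapsto p.$$

We rule this out with a power operation. Let $Y=\mathrm{Conf}_p(\bR^3)/C_p$. Every $\E_3$-ring $A$ has a natural $p$th power operation $\mathrm{Pow}:\pi_0A\to A^0(Y)$. Since $\bN$ is discrete, $\mathrm{Pow}(s)$ is the constant class $s^p$. Hence $\mathrm{Pow}(p)=p^p$ in $E^0(Y)$.

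On the other hand, $\mathrm{Pow}(p)$ comes from $\bS^0(BC_p)$, where it is the class of the $C_p$-set $\{1,\dots,p\}^p$. This set has $p$ fixed points and $p^{p-1}-1$ free orbits. By Quillen's formula \cite{Quillen}, the class of a free orbit in $\ell^0(BC_p)$ is $[p](c)/c$, where $c$ is the Euler class of a faithful character. For a suitable choice of $v_1$, its image in $E^0(BC_p)$ is $p+v_1c^{p-1}$. Therefore
$$\mathrm{Pow}(p)-p^p=(p^{p-1}-1)\,v_1c^{p-1}\in E^0(Y).$$
The right side is the image of $-c^{p-1}$ under $\HH^{2p-2}(Y;\F_p)\to E^0(Y)$. This map is injective, since $\HH^{-1}(Y;\Z_p)=0$. By a theorem of F.~Cohen, the map
$$\HH^i(BC_p;\F_p)\longrightarrow\HH^i(\mathrm{Conf}_p(\bR^d)/C_p;\F_p)$$
is injective for $i\le(d-1)(p-1)$; see \cite[Chapter III]{CLM} or \cite[Theorem 6.1]{BLZ}. Taking $d=3$, we find that $\mathrm{Pow}(p)\neq p^p$, a contradiction.
\end{proof}

\subsection{Comparing two fiber functors}

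\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Suppose that an $E$-linear $\E_3$-monoidal lift exists. Let $\mathcal{M}$ be the Ind-completion of the $\Z_p$-linear category being lifted. Base change around the square \eqref{eq:square} gives a $\Lambda$-linear $\E_3$-monoidal equivalence
$$\Theta:\mathcal{M}_\kappa\xrightarrow{\ \sim\ }\mathcal{M}_\iota$$
which reduces to the identity over $\F_p$. Both sides are products of summands indexed by the characters of the center of $H$. The equivalence $\Theta$ respects these summands, because reduction along $\Lambda\to\F_p$ is conservative. Passing to the trivial character, we may assume that $H$ is adjoint. In particular $\epsilon=1$.

The regular representation is a commutative algebra in $\mathcal{M}$, with a right coaction of the Hopf algebra $\cO(H)$. Base change it along $\kappa$, apply $\Theta$, and then apply the forgetful functor from $\mathcal{M}_\iota$ to $\Lambda$-modules. The result is a smooth $\E_3$-$\Lambda$-algebra $P$ with $X_P=H_{\F_p}$.

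Since $\Theta$ is $\Lambda$-linear, $P$ inherits a right coaction of $\cO(H)_\kappa$. Since $P$ underlies an $\E_3$-algebra in $\mathcal{M}_\iota$, it has a left coaction of $\cO(H)_\iota$. The two coactions are $\E_3$-maps, they commute up to homotopy, and they reduce to the translation actions of $H_{\F_p}$ on itself. By Lemma \ref{lem:J}, the groups $J_\iota(H)$ and $J_\kappa(H)$ act on $J(P)$, and their actions commute. Each action is simply transitive, since this is so on $\F_p$-points and on tangent spaces. A point of $J(P)$ over the identity therefore determines an isomorphism
$$J_\iota(H)\cong J_\kappa(H)$$
of groups over $H(\F_p)$.

Since $H$ is not a torus, it has a root subgroup $\mathbb{G}_a\to H$. Let $u\in H(\F_p)$ be the image of $1$. The map $J_\kappa(\mathbb{G}_a)\to J_\kappa(H)$ is injective by Lemma \ref{lem:J}(1). So Proposition \ref{prop:order} gives a lift of $u$ to $J_\kappa(H)$ of order $p^2$.

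In the semidirect product \eqref{eq:split}, however, any lift $(v,u)$ of $u$ satisfies
$$(v,u)^p=\Big(\sum_{i=0}^{p-1}\mathrm{Ad}(u)^iv,\ 1\Big)=\big((\mathrm{Ad}(u)-1)^{p-1}v,\ 1\big).$$
Root strings have at most four elements, so $(\mathrm{Ad}(u)-1)^4=0$. As $p\ge5$, every lift of $u$ to $J_\iota(H)$ has order $p$. This contradiction proves the theorem.
\end{proof}

\begin{rmk}
The same argument shows that, unless $H$ is a torus, $\cO(H)\otimes\Z_{(p)}$ does not lift to a coalgebra in $\E_3$-$MU_{(p)}$-algebras, even one that is coassociative and counital only up to homotopy. Such a lift would identify $J_\iota(H)$ with $J_\kappa(H)$ directly.
\end{rmk}

\appendix

\section{Proof of Lemma \ref{lem:CS}}\label{app:CS}

Here $O=N((z))\cdot e\subset\Gr$. If $\lambda$ is not in the coroot lattice, then $O$ does not meet $\Gr^{\le\lambda}$ and there is nothing to prove. Otherwise nothing changes when $G$ is replaced by its adjoint group. We may thus assume that there is a coweight $\varsigma$ which pairs to $1$ with each simple root.

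By \eqref{eq:Phi}, $\Phi(\mathcal{J}_!(\lambda))$ is a perfect complex, so it suffices to show that it vanishes modulo each prime $l$. By \cite[Proposition 8.1]{MV}, the derived reduction of $\mathcal{J}_!(\lambda)$ is the analogous sheaf $\mathcal{J}$ with coefficients in $\F_l$. Put $M=\chi_!(\mathcal{J}|_O)$, a constructible complex on $\mathbb{A}^1$. We must show that $\Gamma_c(\{\re\ge0\};M)=0$. A closed half-plane has no compactly supported cohomology, so it is enough to prove that $M$ has locally constant cohomology sheaves.

The varieties and maps that define $M$ are defined over $\Z$. By the spreading out principles of \cite[\S6.1]{BBD}, we may prove the last statement for \'etale sheaves over $\overline{\F}_p$, for all large $p$. We may also enlarge the coefficient field, so that there is a nontrivial Artin--Schreier sheaf $\mathcal{L}$ on $\mathbb{A}^1$.

In this setting we have the following theorem. Let $I_u\subset G[[z]]$ be the preimage of $N$, with the character induced by $\chi_0$. For $\mu$ dominant, the orbit $I_u\cdot z^{\mu+\varsigma}$ carries a rank one local system that is equivariant against the pullback of $\mathcal{L}$. Let $\Delta^{\mathrm{IW}}_{\mu+\varsigma}$ be its extension by zero, shifted to be perverse.

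\begin{thm}[{\cite[\S3]{BGMRR}}]\label{thm:BGMRR}
Convolution with $\Delta^{\mathrm{IW}}_\varsigma$ is an equivalence from $G[[z]]$-equivariant perverse sheaves to Iwahori--Whittaker perverse sheaves on $\Gr$. It carries the standard sheaf $\mathcal{J}$ of highest weight $\lambda$ to $\Delta^{\mathrm{IW}}_{\lambda+\varsigma}$.
\end{thm}

For $\mu$ dominant we have $I_u\cdot z^{\mu+\varsigma}=N[[z]]\cdot z^{\mu+\varsigma}$. Translate by $z^{-\varsigma}$. This replaces $N[[z]]$ by the subgroup $z^{-\varsigma}N[[z]]z^\varsigma$ of $N((z))$, and the character of $I_u$ by the residue character $\chi$. Let $N'$ be a finite dimensional quotient of this subgroup through which $\chi$ and the action $a$ on the relevant supports factor. Up to a shift, the translate of $\Delta^{\mathrm{IW}}_\varsigma*\mathcal{J}$ is
$$a_!(\chi^*\mathcal{L}\boxtimes\mathcal{J}).$$
By Theorem \ref{thm:BGMRR}, this complex is extended by zero from a subset of $N((z))\cdot z^\lambda$. Since $\lambda\ne0$, it vanishes on $O$. The set $O$ is stable under $N'$, and $\chi(nL)=\chi(n)+\chi(L)$ on it. Hence
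$$0=\Gamma_c\big(O;\ a_!(\chi^*\mathcal{L}\boxtimes\mathcal{J})\otimes\chi^*\mathcal{L}^{-1}\big)\simeq\Gamma_c(N')\otimes\Gamma_c(\mathbb{A}^1;M\otimes\mathcal{L}^{-1}).$$
As $N'$ is an affine space, the Fourier transform of $M$ vanishes at a nonzero point. The action of $\mathbb{G}_m$ through $\varsigma$ makes $M$ equivariant for scaling. Its Fourier transform is therefore supported at $0$, and so $M$ is constant. This proves Lemma \ref{lem:CS}. \qed

\end{document}
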